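\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\cont}{\mathrm{cont}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

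\begin{document}

\title{Differentiable solutions to algebraic forcing equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1,\ldots,f_q$ and $f$ be complex polynomials. Is the existence of functions $g_j$ of prescribed regularity with $f_1g_1+\ldots+f_qg_q=f$ an algebraic property of these polynomials? For continuous functions this question is due to Brenner and was answered by Koll\'ar. We answer it for all the classes $C^m$ and $C^{m,\alpha}$. H\"older, Lipschitz and $C^1$ solutions are governed by purely algebraic tests on arcs. For the classes strictly between $C^1$ and $C^\infty$ no algebraic description exists: solvability is not invariant under automorphisms of $\CC$, and every closed semialgebraic set occurs as the locus where an equation has no local solution.
\end{abstract}

\maketitle

\section*{Introduction}

Fix an ideal $I=(f_1,\ldots,f_q)$ and an element $f$ in $\CC[z_1,\ldots,z_n]$. Whether the \emph{forcing equation}
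$$f_1g_1+\ldots+f_qg_q=f$$
can be solved depends on the regularity demanded of the functions $g_j\colon\CC^n\to\CC$. Locally bounded solutions exist exactly when $f$ lies in the integral closure of $I$, and $C^\infty$ solutions exactly when $f\in I$. For a class $\cC$ between these extremes, the polynomials $f$ with a solution of class $\cC$ form an ideal $I^\cC$, the \emph{$\cC$-closure} of $I$ (Section \ref{closuresection}). For instance, $z^2w^2$ lies in the Lipschitz closure of $(z^3,w^3)$ but not in its $C^1$-closure.

Brenner \cite{Br} introduced the continuous closure and asked for an algebraic description of it. He proposed rings of axes as test rings. Epstein and Hochster \cite{EH} showed that these do not always suffice, and Koll\'ar \cite{Ko} found an algebraic description of a different kind. The last remark of \cite{Br} raises the case of differentiable functions. That case has since been studied by real analysis, starting from \cite{FK}. Fefferman and Luli gave criteria for $C^m$ and $C^{m,\alpha}$ solvability \cite{FL1,FL2} and an algorithm for the $C^m$-closure of a real polynomial ideal \cite{FL3}; see also \cite{BCM,PR}. Applied to our equation, these results treat $\CC^n$ as $\RR^{2n}$. They use conjugation and the order of $\RR$, and they leave open whether the closures belong to complex algebraic geometry.

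We settle this for all the classes $C^m$ and $C^{m,\alpha}$, where H\"older exponents are taken to be rational. Our main result (Theorem \ref{main}) is that \emph{the closure is algebraic for continuous, H\"older, Lipschitz, $C^1$ and $C^\infty$ functions, and for none of the other classes}. Here ``algebraic'' may be read in any of three senses: the closure commutes with the field automorphisms of $\CC$; the solvable equations of given size and degree form a constructible set; the set of points at which an equation has no local solution is Zariski closed.

On the positive side we give explicit descriptions, valid on singular varieties as well. The Lipschitz closure is tested by one-dimensional rings, namely rings of axes whose branches may be tangent to each other (Theorem \ref{lipschitz}). So the form of description proposed in \cite{Br}, which fails for continuous functions, is correct for Lipschitz functions. The $C^1$-closure is tested by \emph{holomorphic} $1$-jets along finitely many arcs (Theorem \ref{c1}). The difficulty is that a $C^1$ solution also has derivatives with respect to $\bar z$. We first show that a $C^m$ solution can always be replaced by a $C^{m,\alpha}$ solution for some $\alpha>0$ (Theorem \ref{improve}). We then remove the $\bar z$-derivatives by averaging over automorphisms of a field of generalized power series.

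Beyond $C^1$ these derivatives cannot be removed, and forcing equations can detect whether a complex number is real. For $C^m$ with $2\le m<\infty$, and for $C^{m,\alpha}$ with $m\geq1$, we realize an arbitrary closed semialgebraic set as the locus where a forcing equation over a polynomial ring has no local solution (Theorem \ref{universal}). What remains true is an algebraic approximation, with a loss of derivatives that does not depend on the degrees of the polynomials (Theorem \ref{loss}).

The one deep analytic result that we use is the finiteness principle of Fefferman and Luli (Theorem \ref{finiteness}). The Lipschitz criterion follows from it quickly; the main new arguments are in Sections \ref{improvesection}--\ref{universalsection}. For an equation with one unknown, the Lipschitz case goes back to Pham and Teissier \cite{PT}, and differentiable weakly holomorphic functions were studied by Spallek \cite{Sp} and Bloom \cite{Bl}.

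\section{The differentiable closures}\label{closuresection}

Throughout, $R$ is the coordinate ring of a reduced algebraic set $X\subseteq\CC^n$. A \emph{class} $\cC$ is one of $C^m$, $C^{m,\alpha}$, $C^\infty$, where $m\in\NN$ and $\alpha\in(0,1]$ is rational. Differentiability is meant in the real sense, and H\"older conditions are local. For the standard facts on semialgebraic sets we refer to \cite{BCR}.

\begin{definition}
A \emph{forcing system} on $X$ is a linear system $Ag=F$, where $A$ is a $p\times q$ matrix over $R$ and $F\in R^p$. A \emph{$\cC$-solution at $x\in X$} is a map $g\colon U\to\CC^q$ of class $\cC$ on a neighborhood $U\subseteq\CC^n$ of $x$ such that $Ag=F$ on $X\cap U$. The points at which there is no $\cC$-solution form the \emph{obstruction locus}.

For $I=(f_1,\ldots,f_q)\subseteq R$ and $f\in R$ we write $f\in I^\cC$ if the equation $\sum f_jg_j=f$ has empty obstruction locus.
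\end{definition}

The obstruction locus is closed in the complex topology. By a partition of unity, it is empty if and only if there is a global solution. The ideal $I^\cC$ depends neither on the generators nor on the embedding of $X$, and $I^{C^0}$ is the continuous closure $I^\cont$. Systems are convenient in constructions, but they are no more general than single equations.

\begin{lemma}\label{idealization}
Let $Ag=F$ be a forcing system on $\CC^n$ with obstruction locus $B$. In $\CC[z_1,\ldots,z_n,T_1,\ldots,T_p]$ let $I$ be generated by the elements $\sum_iT_iA_{ij}$, $1\le j\le q$, and by all products $T_iT_j$. Put $f=\sum_iT_iF_i$. Then the forcing equation for $I$ and $f$ has obstruction locus $B\times\{0\}$.
\end{lemma}
\begin{proof}
Where $T\ne0$, one of the generators $T_i^2$ is a unit. A solution of the system at $x$ gives a solution of the equation at $(x,0)$. Conversely, take a solution at $(x,0)$ and let $g_j(z,T)$ be the coefficient of the $j$th generator of the first kind. Restrict to the $T_i$-axis, divide by $T_i$ and let $T_i\to0$. This gives $\sum_jA_{ij}(z)g_j(z,0)=F_i(z)$.
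\end{proof}

We will use repeatedly that a smooth function on $\CC^n\setminus\{0\}$ which is positively homogeneous of degree at least $m+1$ extends by zero to a function of class $C^{m,1}$. For $m=0$ the next statement is essentially contained in \cite[Theorem 1.3 and Proposition 5.2]{Br}, and the solutions are the ones used there.

\begin{proposition}\label{homogeneous}
Let $I\subset\CC[z_1,\ldots,z_n]$ be generated by forms of degree $d$ and be primary to $\fm=(z_1,\ldots,z_n)$. Then $I^{C^m}=I^{C^{m,1}}=I+\fm^{d+m+1}$.
\end{proposition}
\begin{proof}
If $f$ is a form of degree at least $d+m+1$, then $g_j=f\bar f_j/\sum_i|f_i|^2$ is a $C^{m,1}$ solution. Conversely, let $g$ be a $C^m$ solution for some $f$, and let $P_j(z,\bar z)$ be the Taylor polynomial of order $m$ of $g_j$ at $0$. Then $f-\sum f_jP_j=o(|z|^{d+m})$, so this polynomial lies in $(z,\bar z)^{d+m+1}$. Now treat $\bar z$ as an independent variable and set it equal to zero.
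\end{proof}

\begin{remark}\label{smooth}
The same argument with full Taylor series shows that a forcing equation on $\CC^n$ has a $C^\infty$ solution at $x$ if and only if $f\in I\,\CC[[z-x]]$, that is, if and only if $f\in IR_x$. This well-known fact gives $I^{C^\infty}=I$.
\end{remark}

The following example shows in its simplest form what happens beyond the first derivative.

\begin{example}\label{threebranches}
For $c\ne0,1$ let $X\subset\CC^2$ be the curve $w(w-z^4)(w-cz^4)=0$, and consider the equation $zg=w(w-z^4)$. It prescribes the values $0$, $0$ and $c(c-1)z^7$ for $g$ on the three branches. If $c\notin\RR$, then
$$g=\frac{c(c-1)}{c-\bar c}\Bigl(z^3w-\frac{z^7}{\bar z^4}\,\bar w\Bigr)$$
is a solution of class $C^{2,1}$. If $c\in\RR$, then for $t>0$ the points $(t,0)$, $(t,t^4)$, $(t,ct^4)$ lie on a real line, and the second divided difference of $g$ at these points is $1/t$. So there is no $C^2$ solution. Thus the equation is solvable in $C^2$ for $c=\sqrt[3]{2}\,e^{2\pi i/3}$, but not for the conjugate number $c=\sqrt[3]{2}$.
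\end{example}

\section{Whitney fields and arcs}

Fix a forcing system $Ag=F$ on $X$ and an order $m\in\NN$. For $\beta\in\NN^{2n}$ we write $\partial^\beta$ for the corresponding derivative with respect to $z$ and $\bar z$.

\begin{definition}
Let $x_1,\ldots,x_l\in X$ be distinct and put $d_{ij}=|x_i-x_j|$. A \emph{field} on these points is a tuple $P=(P_1,\ldots,P_l)$ of elements of $\CC[z,\bar z]^q$ of degree at most $m$ with $A(x_i)P_i(x_i)=F(x_i)$ for all $i$. It is \emph{holomorphic} if no $P_i$ involves $\bar z$. We set
$$\|P\|=\max_{i,\,|\beta|\le m}|\partial^\beta P_i(x_i)|,\qquad
e_{ij}=\max_{|\beta|\le m}\frac{|\partial^\beta(P_i-P_j)(x_i)|}{d_{ij}^{\,m-|\beta|}}\quad(i\ne j).$$
The field is \emph{$(M,\alpha)$-bounded} if $\|P\|\le M$ and $e_{ij}\le Md_{ij}^\alpha$ for all $i\neq j$.

Condition $W(l,\alpha)$ holds at $x$ if there are $r,M>0$ such that every set of at most $l$ points of $X$ at distance less than $r$ from $x$ carries an $(M,\alpha)$-bounded field. Condition $W^\hol(l,\alpha)$ is the same with holomorphic fields.
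\end{definition}

The finiteness principle reads as follows. It is proved in \cite{FL1}, on the basis of \cite{Fe}; for $m=0$ see also \cite{BS}.

\begin{theorem}[Fefferman--Luli]\label{finiteness}
There is a number $k=k(m,n,q)\geq2$ with the following property. Let $0<\alpha\le1$, let $E\subseteq\CC^n$ be any set, and let $H(y)\subseteq\CC^q$, $y\in E$, be real affine subspaces. Suppose that there is an $M$ such that for every subset $S\subseteq E$ with at most $k$ points some map $\CC^n\to\CC^q$ of $C^{m,\alpha}$-norm at most $M$ takes a value in $H(y)$ at each $y\in S$. Then some $C^{m,\alpha}$ map takes a value in $H(y)$ at each $y\in E$.
\end{theorem}

From now on $k$ denotes this number. It does not depend on $\alpha$.

\begin{corollary}\label{Wcriterion}
If there is a $C^{m,\alpha}$ solution at $x$, then $W(l,\alpha)$ holds at $x$ for every $l$. If $W(k,\alpha)$ holds at $x$, then there is a $C^{m,\alpha}$ solution at $x$.
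\end{corollary}
\begin{proof}
For the first statement take the Taylor polynomials of the solution. For the second, Whitney's extension theorem \cite[Chapter VI]{St} extends an $(M,\alpha)$-bounded field to a map whose $C^{m,\alpha}$-norm is at most a fixed multiple of $M$. Apply Theorem \ref{finiteness} to the intersection $E$ of $X$ with a small ball and to $H(y)=\{v:A(y)v=F(y)\}$.
\end{proof}

We now replace points by arcs. Put $V=\CC[[t]]$. An \emph{arc at $x$} is a point $\gamma\in X(V)$ with $\gamma(0)=x$, and $\bar\gamma$ is obtained by conjugating its coefficients. The order of a vector or matrix is the least order of an entry. The \emph{contact} of two distinct arcs $\gamma_i,\gamma_j$ at $x$ is $\nu_{ij}=\ord(\gamma_i-\gamma_j)\geq1$.

\begin{definition}
Distinct arcs $\gamma_1,\ldots,\gamma_l$ at $x$ \emph{pass the test $(m,\alpha)$} if there are $P_i\in V[z,\bar z]^q$ of degree at most $m$ such that $A(\gamma_i)P_i(\gamma_i,\bar\gamma_i)=F(\gamma_i)$ and
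\begin{equation}\label{test}
\ord\partial^\beta(P_i-P_j)(\gamma_i,\bar\gamma_i)\geq(m+\alpha-|\beta|)\,\nu_{ij}\qquad(i\ne j,\ |\beta|\le m).
\end{equation}
They pass the \emph{holomorphic test $(m,\alpha)$} if the $P_i$ can be chosen in $V[z]^q$.
\end{definition}

The holomorphic test involves neither conjugation nor absolute values. It makes sense over any field, and it is preserved by the field automorphisms of $\CC$, acting on the coefficients of all the data. For $m=0$ the two tests coincide.

For a divisible ordered abelian group $\Gamma$, the field $\RR((t^\Gamma))$ of formal series with well-ordered support is real closed. Its algebraic closure is $\CC((t^\Gamma))$, with conjugation acting on coefficients. By the Tarski--Seidenberg principle, semialgebraic statements carry over from $\RR$ to this field, and so we may speak of fields on points of $X(\CC((t^\Gamma)))$. We have $|h|\le M|h'|^\alpha$ for some real $M$ if and only if $\ord h\geq\alpha\ord h'$. Hence a field on points infinitely close to $x$ is $(M,\alpha)$-bounded for some real $M$ if and only if its coefficients have nonnegative order and \eqref{test} holds.

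\begin{proposition}\label{arcs}
Condition $W(l,\alpha)$ holds at $x$ if and only if every family of at most $l$ distinct arcs at $x$ passes the test $(m,\alpha)$. The same is true for $W^\hol(l,\alpha)$ and the holomorphic test.
\end{proposition}
\begin{proof}
The proof is the same in both cases. Suppose that the condition holds with constants $r$ and $M$. It then holds over $\CC((t^\QQ))$ with the same constants. So a given family of arcs carries a field whose coefficients are series of nonnegative order and which satisfies \eqref{test}. Deleting all terms with nonintegral exponent is a $\CC((t))$-linear operation that does not lower orders. It turns this field into one with coefficients in $V$.

Now suppose that the condition fails. Consider the tuples $(\eps,x_1,\ldots,x_{l'})$ in which $\eps>0$ and the $x_i$ are distinct points of $X$, at distance less than $\eps$ from $x$, carrying no $(1/\eps,\alpha)$-bounded field. For some $l'\le l$ this semialgebraic set has $(0,x,\ldots,x)$ in its closure. The curve selection lemma gives a point $(\eps(t),\gamma_1,\ldots,\gamma_{l'})$ of the set whose coordinates are power series and which specializes to $(0,x,\ldots,x)$. If these arcs passed the test, they would carry an $(M,\alpha)$-bounded field with $M$ real. This is impossible, since $M<1/\eps(t)$.
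\end{proof}

\begin{theorem}\label{arccriterion}
A forcing system has a $C^{m,\alpha}$ solution at $x$ if and only if every finite family of distinct arcs at $x$ passes the test $(m,\alpha)$. It is enough to consider families of at most $k$ arcs.
\end{theorem}
\begin{proof}
Combine Corollary \ref{Wcriterion} with Proposition \ref{arcs}.
\end{proof}

\section{Rings of axes with contact}

For $m=0$ the criterion can be expressed by a category of test rings.

\begin{definition}
Let $\nu=(\nu_{ij})_{1\le i\ne j\le l}$ be a symmetric array of positive rational numbers. The \emph{ring of axes with contact $\nu$} is
$$T_\nu=\{(h_1,\ldots,h_l)\in V^l:\ \ord(h_i-h_j)\geq\nu_{ij}\text{ for all }i\neq j\}.$$
\end{definition}

This is a complete local ring of dimension one with $l$ smooth branches. If all $\nu_{ij}$ are equal to $1$, it is the ordinary ring of axes $\CC[[x_1,\ldots,x_l]]/(x_ix_j,\ i\ne j)$. For $\alpha\le1$ we have $T_\nu\subseteq T_{\alpha\nu}$.

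\begin{theorem}\label{lipschitz}
Let $I\subseteq R$ be an ideal and $f\in R$. Then $f$ lies in the Lipschitz closure of $I$ if and only if $\varphi(f)\in\varphi(I)T_\nu$ for every $\nu$ and every $\CC$-algebra homomorphism $\varphi\colon R\to T_\nu$.

More generally, $f\in I^{C^{0,\alpha}}$ if and only if $\varphi(f)\in\varphi(I)T_{\alpha\nu}$ for all such $\nu$ and $\varphi$.
\end{theorem}
\begin{proof}
A homomorphism $\varphi\colon R\to T_\nu$ is the same as a family of arcs $\gamma_1,\ldots,\gamma_l$ at a common point with $\ord(\gamma_i-\gamma_j)\geq\nu_{ij}$. Let $I=(f_1,\ldots,f_q)$. The containment $\varphi(f)\in\varphi(I)T_{\alpha\nu}$ means that there are $v_i\in V^q$ which solve the forcing equation along $\gamma_i$ and satisfy $\ord(v_i-v_j)\geq\alpha\nu_{ij}$. If the distinct arcs among the $\gamma_i$ pass the test $(0,\alpha)$, then such $v_i$ exist. Conversely, for distinct arcs with contacts $\nu$, the containment is exactly the test $(0,\alpha)$. So the result follows from Theorem \ref{arccriterion}.
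\end{proof}

\section{Continuity and H\"older continuity}\label{improvesection}

We want to reduce the class $C^m$ to the classes $C^{m,\alpha}$. For $m=0$ this also follows from the existence of semialgebraic solutions \cite{FK}. Our argument works with finite sets of points only. It rests on a {\L}ojasiewicz inequality for alternating quantifiers.

\begin{lemma}\label{alternating}
Let $\Phi(\eps_1,\delta_1,\ldots,\eps_s,\delta_s)$ be a semialgebraic condition on positive real numbers which stays true when an $\eps_j$ is increased or a $\delta_j$ is decreased. Suppose that
$$\forall\eps_1\,\exists\delta_1\,\cdots\,\forall\eps_s\,\exists\delta_s\ \Phi .$$
Then there is an integer $N\geq1$ such that $\Phi$ holds whenever all $\eps_j\le1/2$ and $\delta_j=(\eps_1\cdots\eps_j)^N$ for all $j$.
\end{lemma}
\begin{proof}
Let $\Phi_l$ be the condition on $\eps_1,\delta_1,\ldots,\eps_l,\delta_l$ obtained by applying the last $s-l$ pairs of quantifiers. It is semialgebraic and monotone in the same way. We prove the assertion for $\Phi_l$ by induction on $l$. The condition $\Phi_0$ is true by hypothesis. Suppose that $N$ works for $\Phi_{l-1}$.

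Fix $\eta\in(0,1/2]$. We claim that there is a $\delta>0$ such that $\Phi_l$ holds for all $\eps\in[\eta,1/2]^l$, with $\delta_j=(\eps_1\cdots\eps_j)^{2N}$ for $j<l$ and $\delta_l=\delta$. Given a point $\eps^0$ of this cube, put $\eps_j'=(\eps_j^0)^{3/2}$ for $j\le l$ and $\delta_j'=(\eps_1'\cdots\eps_j')^N$ for $j<l$. Since $\Phi_{l-1}$ holds for these values, there is a $\delta_l'>0$ for which $\Phi_l$ holds. For $\eps$ close to $\eps^0$ we have $\eps_j>\eps_j'$ and $(\eps_1\cdots\eps_j)^{2N}<\delta_j'$. By monotonicity, $\delta_l'$ works in a neighborhood of $\eps^0$. The claim follows by compactness.

Let $\delta(\eta)$ be the supremum of the admissible $\delta\le1$. This is a positive nondecreasing semialgebraic function on $(0,1/2]$. Hence there is an integer $N'\geq2N$ with $\eta^{N'}<\delta(\eta)$ for all $\eta$. Taking $\eta=\eps_1\cdots\eps_l$ shows that $N'$ works for $\Phi_l$.
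\end{proof}

\begin{theorem}\label{improve}
A forcing system which has a $C^m$ solution at $x$ has a $C^{m,\alpha}$ solution at $x$ for some $\alpha>0$. Moreover, for data of given size and degree, the existence of a $C^m$ solution at $x$ is a semialgebraic condition on $x$ and on the coefficients of the data.
\end{theorem}
\begin{proof}
Put $s=\binom k2$. For $r,M>0$ let $\Phi_{r,M}(\eps_1,\delta_1,\ldots,\eps_s,\delta_s)$ be the following statement: every set of at most $k$ points of $X$ at distance less than $r$ from $x$ carries a field with $\|P\|\le M$ such that
$$d_{ij}\le\delta_l\ \Longrightarrow\ e_{ij}\le\eps_l\qquad\text{for all }i\ne j\text{ and all }l.$$
It is semialgebraic and monotone. Consider the semialgebraic condition
\begin{equation}\label{star}
\exists r\,\exists M\ \forall\eps_1\,\exists\delta_1\,\cdots\,\forall\eps_s\,\exists\delta_s\ \Phi_{r,M}.
\end{equation}
The Taylor polynomials of a $C^m$ solution show that \eqref{star} holds, since its derivatives of order $m$ are uniformly continuous on a closed ball. So both assertions follow once we show that \eqref{star} yields a $C^{m,\alpha}$ solution.

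Choose $r$ and $M$ as in \eqref{star} and $N$ as in Lemma \ref{alternating}. Put $\alpha=1/(Ns)$ and shrink $r$ so that $(2r)^\alpha\le1/2$. Take at least two and at most $k$ points in the ball. List their mutual distances as $d_1\geq\ldots\geq d_s$, repeating the last one if necessary, and put $\eps_l=d_l^\alpha$. Then
$$\delta_l=(\eps_1\cdots\eps_l)^N\geq\eps_l^{Ns}=d_l .$$
Hence the points carry a field with $\|P\|\le M$ and $e_{ij}\le d_{ij}^\alpha$. For a single point there is only the bound on $\|P\|$ to check, and $\Phi_{r,M}$ provides it. Thus $W(k,\alpha)$ holds, and Corollary \ref{Wcriterion} applies.
\end{proof}

\begin{corollary}\label{continuous}
A forcing system has a continuous solution at $x$ if and only if there is an $\alpha>0$ such that every finite family of distinct arcs at $x$ passes the test $(0,\alpha)$.
\end{corollary}
\begin{proof}
Combine Theorems \ref{improve} and \ref{arccriterion}.
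\end{proof}

\begin{example}
Let $I=(u^2,v^2,uvx^2)\subset\CC[u,v,x]$. Epstein and Hochster \cite[Section 9]{EH} show that $uvx$ lies in the axes closure of $I$ but not in $I^\cont$. The second fact is visible on the arcs $(t^N,0,t)$, $(0,t^N,t)$, $(t^N,t^N,t)$, which have contact $N$. Along them the forcing equation says $g_1=0$, $g_2=0$ and $g_1+g_2+t^2g_3=t$, respectively. These solutions cannot be congruent modulo $t^2$. So the test $(0,\alpha)$ fails as soon as $\alpha N>1$.
\end{example}

\section{The $C^1$-closure}

In this section $m=1$. Written out, distinct arcs $\gamma_i$ pass the holomorphic test $(1,\alpha)$ if there are vectors $v_i\in V^q$ and $q\times n$ matrices $a_i$ over $V$ with $A(\gamma_i)v_i=F(\gamma_i)$ and
$$\ord(a_i-a_j)\geq\alpha\nu_{ij},\qquad
\ord\bigl(v_i-v_j-a_j(\gamma_i-\gamma_j)\bigr)\geq(1+\alpha)\nu_{ij}.$$

\begin{theorem}\label{c1}
A forcing system has a $C^1$ solution at $x$ if and only if there is an $\alpha>0$ such that every family of at most $k$ distinct arcs at $x$ passes the holomorphic test $(1,\alpha)$.
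\end{theorem}
\begin{proof}
The condition is sufficient by Theorem \ref{arccriterion}. Conversely, suppose that there is a $C^1$ solution at $x$. By Theorem \ref{improve} and Corollary \ref{Wcriterion} there is an $\alpha>0$ such that $W(l,\alpha)$ holds at $x$ for \emph{every} $l$. By Proposition \ref{arcs} it is enough to prove $W^\hol(k,1/N)$ for some $N$. Assume that this fails for all $N$.

\emph{A limit configuration.} For $N\geq2$ let $\Psi_N$ be the following semialgebraic condition on a tuple: it consists of distinct points of $X$ at distance less than $1/N$ from $x$, and it carries no $(N,1/N)$-bounded holomorphic field. All distances are at most $1$, so $\Psi_{N+1}$ implies $\Psi_N$. By assumption there is an $l\le k$ such that each $\Psi_N$ is satisfied by some $l$-tuple. Therefore some $l$-tuple over an ultrapower of $\RR$ satisfies all the $\Psi_N$. This ultrapower embeds as an $\RR$-algebra into $\RR((t^\Gamma))$ for a divisible ordered group $\Gamma$, by Kaplansky's embedding theorem (\cite{Ka}; see also \cite[Section 3]{DMM}). We obtain points $\gamma_1,\ldots,\gamma_l$ of $X$ over $K=\CC((t^\Gamma))$ which satisfy all the $\Psi_N$. In particular $\nu_{ij}=\ord(\gamma_i-\gamma_j)>0$.

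Let $O$ be the valuation ring of $K$, and let
$$\fp_{ij}=\{h\in O:\ N\ord h\geq\nu_{ij}\text{ for some }N\in\NN\}$$
be the radical of the ideal $t^{\nu_{ij}}O$. We will find vectors $v_i$ and matrices $a_i$ over $O$ with $A(\gamma_i)v_i=F(\gamma_i)$ and
\begin{equation}\label{goal}
a_i\equiv a_j \pmod{\fp_{ij}},\qquad
v_i-v_j\equiv a_j(\gamma_i-\gamma_j)\pmod{t^{\nu_{ij}}\fp_{ij}}.
\end{equation}
Then the polynomials $v_i+a_i(z-\gamma_i)$ form a holomorphic field which is $(N,1/N)$-bounded for large $N$. This contradicts $\Psi_N$.

\emph{Rotations.} A character $\chi\colon\Gamma\to S^1$ defines a $\CC$-algebra automorphism $\sigma$ of $K$ by $\sum c_\lambda t^\lambda\mapsto\sum\chi(\lambda)c_\lambda t^\lambda$. These automorphisms commute with each other, preserve orders, and satisfy
\begin{equation}\label{conj}
\overline{\sigma h}=\sigma^{-1}\bar h .
\end{equation}
For each unordered pair $\{i,j\}$ let $\Delta_{ij}$ be the subgroup of all $\lambda\in\Gamma$ with $N|\lambda|<\nu_{ij}$ for all $N\in\NN$. No nonzero multiple of $\nu_{ij}$ lies in $\Delta_{ij}$, and $S^1$ is divisible. Hence there is a character which is trivial on $\Delta_{ij}$ and sends $\nu_{ij}$ to $\sqrt{-1}$. Let $\sigma_{ij}$ be the corresponding automorphism. The terms of a series $h\in O$ whose exponents lie in $\Delta_{ij}$ are fixed by $\sigma_{ij}$, and the remaining terms form an element of $\fp_{ij}$. Therefore
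\begin{align}
\sigma_{ij}h&\equiv h\pmod{\fp_{ij}}&&\text{for }h\in O,\label{fix}\\
\sigma_{ij}^{-2}h&\equiv-h\pmod{t^{\nu_{ij}}\fp_{ij}}&&\text{for }h\in t^{\nu_{ij}}O.\label{flip}
\end{align}
For a set $J$ of pairs put $\sigma_J=\prod_{\{i,j\}\in J}\sigma_{ij}$. There are $2^s$ such sets, where $s=\binom l2$.

\emph{Averaging.} The points $\sigma_J\gamma_i$ form a finite subset $Y\subset X(K)$, and all of them are infinitely close to $x$. We apply $W(2^sl,\alpha)$ over $K$ to the whole of $Y$. It gives for each $y\in Y$ a polynomial
$$v(y)+a(y)(z-y)+b(y)(\bar z-\bar y)$$
with coefficients in $O$ and $A(y)v(y)=F(y)$. For $y\neq y'$ and $\nu=\ord(y-y')$ we have
\begin{gather}
\ord\bigl(a(y)-a(y')\bigr)\geq\alpha\nu,\qquad\ord\bigl(b(y)-b(y')\bigr)\geq\alpha\nu,\label{first}\\
\ord\bigl(v(y)-v(y')-a(y')(y-y')-b(y')(\bar y-\bar y')\bigr)\geq(1+\alpha)\nu.\label{second}
\end{gather}
Define
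$$v_i=2^{-s}\sum_J\sigma_J^{-1}v(\sigma_J\gamma_i),\qquad a_i=2^{-s}\sum_J\sigma_J^{-1}a(\sigma_J\gamma_i).$$
The coefficients of $A$ and $F$ are fixed by $\sigma_J$, so $A(\gamma_i)v_i=F(\gamma_i)$. Fix $i\ne j$. The points $y=\sigma_J\gamma_i$ and $y'=\sigma_J\gamma_j$ have contact $\nu_{ij}$, so \eqref{first} gives the first congruence in \eqref{goal}. Apply $\sigma_J^{-1}$ to \eqref{second} for these points, use \eqref{conj}, and sum over $J$. Modulo $t^{\nu_{ij}}\fp_{ij}$ we obtain
\begin{equation}\label{remainder}
v_i-v_j-a_j(\gamma_i-\gamma_j)\equiv2^{-s}\sum_Jb_J\cdot\sigma_J^{-2}(\bar\gamma_i-\bar\gamma_j),
\qquad b_J=\sigma_J^{-1}b(\sigma_J\gamma_j).
\end{equation}
We pair each $J$ not containing $\{i,j\}$ with $J'=J\cup\{\{i,j\}\}$. By \eqref{fix} the points $\sigma_{J'}\gamma_j$ and $\sigma_J\gamma_j$ are congruent modulo $\fp_{ij}$. By \eqref{first}, and because $\fp_{ij}$ is a radical ideal, the values of $b$ at these two points are congruent as well. Using \eqref{fix} again we get $b_{J'}\equiv b_J$ modulo $\fp_{ij}$. On the other hand, \eqref{flip} gives
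$$\sigma_{J'}^{-2}(\bar\gamma_i-\bar\gamma_j)\equiv-\sigma_J^{-2}(\bar\gamma_i-\bar\gamma_j)\pmod{t^{\nu_{ij}}\fp_{ij}},$$
and both sides have entries in $t^{\nu_{ij}}O$. So the terms for $J$ and $J'$ in \eqref{remainder} cancel modulo $t^{\nu_{ij}}\fp_{ij}$. This proves \eqref{goal}.
\end{proof}

\begin{remark}
The averaging takes an exponent $\alpha$ to an exponent $1/N$ which may be much smaller. This cannot be avoided: by Corollary \ref{family} below, the $C^{1,\alpha}$-closure is not algebraic for any fixed $\alpha$.
\end{remark}

\section{Semialgebraic sets as obstruction loci}\label{universalsection}

Example \ref{threebranches} prescribes the values of $g$ on a singular curve. To do the same over a polynomial ring, it is not enough to add the equations of the curve to the ideal, because that also forces the $\bar z$-derivatives of $g$ to vanish along the curve. The borderline case of Proposition \ref{homogeneous} gives a way to prescribe the values alone.

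\begin{lemma}\label{gadget}
Let $\tau=(\tau_1,\ldots,\tau_l)\colon\CC^n\to\CC^l$ be a polynomial map, $l\geq2$, and let $\varphi$ be a polynomial. Consider the forcing equation
\begin{equation}\label{gadgeteq}
(\tau_1\tau_2)^{m+1}(g-\varphi)=\tau_1^{m+2}g_1+\ldots+\tau_l^{m+2}g_l
\end{equation}
in the unknowns $g,g_1,\ldots,g_l$, and let $x\in\CC^n$.
\begin{enumerate}
\item Let $g$ be of class $C^{m,1}$ near $x$. Suppose that $g-\varphi$ lies in the ideal generated by the $\tau_i$ and $\bar\tau_i$ in the ring of $C^{m,1}$ germs at $x$, as is automatic if $\tau(x)\ne0$. Then $g$ is part of a $C^{m,1}$ solution at $x$.
\item Suppose that $x$ is the origin of a complex affine plane, with coordinates $s_1,s_2$, on which $\tau=(s_1,s_2,0,\ldots,0)$. Then every $C^m$ solution at $x$ satisfies $g(x)=\varphi(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On $\CC^l\setminus\{0\}$ the functions
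$$\psi_j(\tau)=\frac{(\tau_1\tau_2)^{m+1}\,\bar\tau_j^{m+2}}{\sum_i|\tau_i|^{2m+4}}$$
are smooth and homogeneous of degree $m$. So $\tau_i\psi_j$ and $\bar\tau_i\psi_j$ extend by zero to $C^{m,1}$ functions. Hence $g_j=(g-\varphi)\psi_j(\tau)$, extended by zero, is of class $C^{m,1}$. These functions solve \eqref{gadgeteq}.

(2) Put $c=g(x)-\varphi(x)$. Let $P_1,P_2$ be the Taylor polynomials of order $m$ of $g_1,g_2$ on the plane. Then $c(s_1s_2)^{m+1}-s_1^{m+2}P_1-s_2^{m+2}P_2$ is a polynomial in $s,\bar s$ of degree at most $2m+2$ which is $o(|s|^{2m+2})$. So it is zero. Its coefficient of $(s_1s_2)^{m+1}$ is $c$.
\end{proof}

\begin{theorem}\label{universal}
Let $\cC$ be $C^m$ with $2\le m<\infty$, or $C^{m,\alpha}$ with $m\geq1$. Let $B\subseteq\CC^r$ be a closed semialgebraic set. Then there is a forcing equation over a polynomial ring in $n\geq r$ variables whose obstruction locus for $\cC$ is $B\times\{0\}\subseteq\CC^r\times\CC^{n-r}$.
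\end{theorem}
\begin{proof}
By Lemma \ref{idealization} it suffices to construct a forcing system, and we may assume $B\neq\emptyset$. If $m\geq2$ we reset $\alpha=1$. In all cases $\cC$ contains $C^{m,1}$ and is contained in both $C^m$ and $C^{1,\alpha}$.

\emph{A presentation of $B$.} There are $d\geq2$ and complex polynomials $Q_1,\ldots,Q_s$ in $(u,\xi)\in\CC^r\times\CC^d$, with $Q_s=\xi_d-2$, such that
$$Z=\{(u,\xi)\in\CC^r\times\RR^d:\ Q_1=\ldots=Q_s=0\}$$
projects properly onto $B$. Indeed, $B$ is a finite union of sets $\{h_{i1}\geq0,\ldots,h_{il}\geq0\}$, where the $h_{ij}$ are real polynomials in the real and imaginary parts of $u$ \cite[Theorem 2.7.2]{BCR}. Take $\xi=(\xi',\xi'',\eta,\xi_d)$ and the polynomials
$$u_j-\xi_j'-\sqrt{-1}\,\xi_j''\quad(1\le j\le r),\qquad\prod_i\sum_j\bigl(h_{ij}(\xi',\xi'')-\eta_j^2\bigr)^2,\qquad\xi_d-2 .$$
The set $Z$ is the zero set in $\CC^r\times\CC^d$ of the real polynomial
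$$D(u,\xi)=\sum_j|\xi_j-\bar\xi_j|^2+\sum_\mu|Q_\mu(u,\xi)|^2 .$$
By H\"ormander's inequality \cite{Ho} there are $c,L>0$ with
\begin{equation}\label{hormander}
D(u,\xi)\geq c\,\min\{1,\dist((u,\xi),Z)\}^L\,(1+|u|+|\xi|)^{-L}.
\end{equation}

\emph{The system.} We work on the affine space with coordinates $u\in\CC^r$, $y\in\CC^d$, $z\in\CC$, $w\in\CC^d$. Where $z\ne0$ we put $\xi=y/z$. Choose $E$ such that all $\tilde Q_\mu=z^EQ_\mu(u,y/z)$ are polynomials. Let $a\geq1$ and $b\geq2$ be integers, to be fixed below, and let $e_1,\ldots,e_d$ be the standard basis of $\CC^d$. The system consists of the $d+2$ equations \eqref{gadgeteq} for
\begin{align*}
\tau^\omega&=w-z^b\omega,&\varphi^\omega&=0&&(\omega=0,e_1,\ldots,e_d),\\
\tau^*&=(w-z^{b-1}y,\ \tilde Q_1,\ldots,\tilde Q_s),&\varphi^*&=z^{a+b}.
\end{align*}
The unknown $g$ is common to all of them, and each has its own further unknowns.

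\emph{Points with $(z,w)\ne0$.} If $z=0$ and $w\neq0$, none of the maps $\tau$ vanishes. If $z\ne0$, at most one of them vanishes, since $\tau^*=0$ implies $w=z^b\xi$ with $\xi_d=2$. Take for $g$ the corresponding $\varphi$, or $g=0$ if there is none. Lemma \ref{gadget}(1) gives a solution.

\emph{Points $(u_0,y_0,0,0)$ with $u_0\notin B$ or $y_0\ne0$.} Near such a point, and for $z\neq0$, the distance from $(u,\xi)$ to $Z$ is bounded away from zero. In the first case this holds because $B$ is closed. In the second case $|\xi|\to\infty$ as $z\to0$, while $Z$ is proper over $\CC^r$. Since $|\xi|=O(|z|^{-1})$, we get $1/D=O(|z|^{-L})$ from \eqref{hormander}. Put
$$\kappa_j=\frac{\bar\xi_j-\xi_j}{D},\qquad\lambda_\mu=\frac{\bar Q_\mu}{z^ED},\qquad\theta=\frac{z^{a+b}}{\bar z^b}.$$
Every derivative of $\kappa_j$ or $\lambda_\mu$ is a polynomial in $u,y,1/z$, their conjugates, and $1/D$. So the derivatives of order at most $m+1$ are $O(|z|^{-N})$, with an integer $N$ that depends neither on the point nor on $a$ and $b$. The derivatives of $\theta$ of order $i$ are $O(|z|^{a-i})$.

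We now fix $a=N+m+2$, and then $b$ with $b\alpha>a$. The functions $z^a\kappa_j$, $\theta\kappa_j$ and $z^{a+b}\lambda_\mu$, together with their derivatives up to order $m+1$, are $O(|z|)$. Hence they extend by zero to functions of class $C^{m+1}$. So does
$$g=\sum_j\kappa_j\,(z^aw_j-\theta\bar w_j).$$
For any $\omega\in\CC^d$ and $\tau=w-z^b\omega$ we have
$$z^aw_j-\theta\bar w_j=z^a\tau_j-\theta\bar\tau_j+z^{a+b}(\omega_j-\bar\omega_j).$$
For $\omega=0,e_1,\ldots,e_d$ the last term vanishes, so that
$$g-\varphi^\omega=\sum_j\bigl(z^a\kappa_j\,\tau^\omega_j-\theta\kappa_j\,\bar\tau^\omega_j\bigr).$$
For $\omega=\xi$ we use $\sum_j\kappa_j(\xi_j-\bar\xi_j)=1-\sum_\mu\lambda_\mu\tilde Q_\mu$ and obtain
$$g-\varphi^*=\sum_{j\le d}\bigl(z^a\kappa_j\,\tau^*_j-\theta\kappa_j\,\bar\tau^*_j\bigr)-\sum_\mu z^{a+b}\lambda_\mu\,\tilde Q_\mu .$$
By continuity these identities also hold on $z=0$. Lemma \ref{gadget}(1) gives a $C^{m,1}$ solution of the system.

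\emph{Points $(u_0,0,0,0)$ with $u_0\in B$.} Choose $\xi_0\in\RR^d$ with $(u_0,\xi_0)\in Z$, and suppose that there is a $\cC$-solution. For small $t>0$ put $G_t(w)=g(u_0,t\xi_0,t,w)$. Lemma \ref{gadget}(2), applied to planes in the direction of $w_1,w_2$, gives
$$G_t(0)=0,\qquad G_t(t^be_j)=0,\qquad G_t(t^b\xi_0)=t^{a+b}.$$
Let $\ell_t$ be the real differential of $G_t$ at $0$. Since $g$ is of class $C^{1,\alpha}$, we have $G_t(w)=\ell_t(w)+O(|w|^{1+\alpha})$ uniformly in $t$. Hence $\ell_t(t^be_j)=O(t^{b+b\alpha})$ for all $j$. As $\ell_t$ is $\RR$-linear and $\xi_0$ is real, the same bound holds for $\ell_t(t^b\xi_0)$. Therefore $t^{a+b}=O(t^{b+b\alpha})$, which contradicts $b\alpha>a$.
\end{proof}

\begin{corollary}\label{family}
For each class $\cC$ as in Theorem \ref{universal} there are an ideal $I_c$ and an element $f_c$ in a polynomial ring, whose generators and coefficients are given by polynomials in $c\in\CC$ over $\QQ$, such that
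$$f_c\in I_c^{\,\cC}\quad\Longleftrightarrow\quad c\notin\RR .$$
\end{corollary}
\begin{proof}
Carry out the construction for $B=\RR\subset\CC$, with $d=2$, $Q_1=u-\xi_1$ and $Q_2=\xi_2-2$. All coefficients are rational. Substitute $u=c$ and apply Lemma \ref{idealization}. For $c\notin\RR$ the local solutions restrict to the slice $u=c$. For $c\in\RR$ there is no solution, since the last step of the proof took place inside this slice.
\end{proof}

\begin{remark}
For these classes the sheaf of holomorphic germs that are $\cC$-linear combinations of the generators of $I$ need not be coherent. Otherwise every obstruction locus would be an analytic set, whereas it can be a closed disc.
\end{remark}

\section{Algebraic approximations}

The holomorphic test is a sufficient algebraic condition for solvability in every class $C^{m,\alpha}$. On affine space it is also necessary, after a loss of derivatives which is independent of the degrees. For $\sigma\in\Aut(\CC)$, the \emph{conjugate system} is obtained by applying $\sigma$ to all coefficients.

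\begin{theorem}\label{loss}
Consider a forcing system with $q$ unknowns on $\CC^n$, and let $k=k(m,n,q)$. Each of the following conditions implies the next.
\begin{enumerate}
\item There is a $C^{km+1}$ solution at $x$.
\item Every family of at most $k$ distinct arcs at $x$ passes the holomorphic test $(m,1)$.
\item For every $\sigma\in\Aut(\CC)$ the conjugate system has a $C^{m,1}$ solution at $\sigma(x)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Condition (2) is preserved by $\sigma$, so it implies (3) by Theorem \ref{arccriterion}. By Proposition \ref{arcs} it remains to deduce $W^\hol(k,1)$ from (1). For a map $g$ let $J_yg$ be the part of its Taylor polynomial of order $m$ at $y$ which does not involve $\bar z-\bar y$. We prove the following by induction on $l$, with constants $c$ depending only on $l,m,n,q$.

\emph{Let $g$ be a $C^{lm+1}$ solution on a ball $U$ of radius at most $1$, with derivatives up to this order bounded by $M$. Let $S\subset U$ have at most $l$ points, and let $x_0\in S$. Then $S$ carries a $(cM,1)$-bounded holomorphic field whose polynomial at $x_0$ is $J_{x_0}g$.}

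This is clear if $S$ is a single point. Otherwise $l\geq2$. As in the usual construction of almost analytic functions, put
$$G(z)=\sum_{\beta\in\NN^n,\ |\beta|\le m}\frac{(\bar x_0-\bar z)^\beta}{\beta!}\,\frac{\partial^{|\beta|}g}{\partial\bar z^\beta}(z).$$
Since $A$ and $F$ are holomorphic, all $\bar z$-derivatives of $g$ solve the homogeneous system. So $G$ is again a solution. It is of class $C^{(l-1)m+1}$, in particular $C^{m+1}$, with bound $cM$. If $P(z,\bar z)$ is the full Taylor polynomial of order $m$ of $g$ at $x_0$, then Taylor's formula in $\bar z$ gives
$$G(z)=P(z,\bar x_0)+O(|z-x_0|^{m+1}).$$
Hence the full Taylor polynomial of $G$ at $x_0$ is $P(z,\bar x_0)=J_{x_0}g=J_{x_0}G$. It follows that
\begin{equation}\label{link}
|\partial^\beta(J_yG-J_{x_0}G)(y)|\le cM\,|y-x_0|^{m+1-|\beta|}\qquad(y\in U,\ |\beta|\le m).
\end{equation}

Put $\delta=\diam S$. We can split $S$ into nonempty sets $S_1\ni x_0$ and $S_2$ at distance at least $\delta/l$, since otherwise any two points of $S$ would be joined by fewer than $l$ steps shorter than $\delta/l$. Choose $y\in S_2$. Apply the induction hypothesis to $(G,S_1,x_0)$ and to $(G,S_2,y)$, and combine the two fields. For $x_i\in S_1$ and $x_j\in S_2$ write
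$$P_i-P_j=(P_i-J_{x_0}G)+(J_{x_0}G-J_yG)+(J_yG-P_j).$$
By induction and \eqref{link}, the derivatives $\partial^\beta$ of each summand are bounded by $cM\delta^{m+1-|\beta|}$ at one point of $S$. As the summands are polynomials of degree at most $m$, the same bounds hold at all points of $S$, with a larger $c$. Since $\delta\le l\,d_{ij}$, we get $e_{ij},e_{ji}\le cMd_{ij}$.
\end{proof}

\section{Which closures are algebraic}

One more observation turns invariance under $\Aut(\CC)$ into a geometric statement.

\begin{lemma}\label{constructible}
Let $K\subset\CC$ be a countable algebraically closed field. A semialgebraic set $S\subseteq\CC^N$ which is invariant under $\Aut(\CC/K)$ is constructible.
\end{lemma}
\begin{proof}
We show by induction on the dimension that $S\cap Z$ is constructible for every irreducible variety $Z\subseteq\CC^N$ defined over $K$. The points of $Z$ that lie on no proper $K$-subvariety form a single orbit. Replacing $S$ by its complement if necessary, we may assume that $S$ misses this orbit. Then $S\cap Z$ is covered by countably many proper $K$-subvarieties. It is also a finite union of connected real analytic manifolds. By Baire's theorem and the identity theorem, each of these manifolds lies in one of the subvarieties. The induction hypothesis applies to their components.
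\end{proof}

\begin{theorem}\label{main}
Let $\cC$ be one of the classes $C^m$, $C^{m,\alpha}$, $C^\infty$. The following are equivalent.
\begin{enumerate}
\item $\cC$ is $C^0$, $C^{0,\alpha}$, $C^1$ or $C^\infty$.
\item We have $\sigma(I^\cC)=\sigma(I)^\cC$ for every ideal $I$ in a polynomial ring over $\CC$ and every $\sigma\in\Aut(\CC)$.
\item There is a $\sigma\in\Aut(\CC)$, different from the identity and from complex conjugation, such that $\sigma(I^\cC)=\sigma(I)^\cC$ for all such $I$.
\item For all $n,q,d$, the tuples $(f_1,\ldots,f_q,f)$ of polynomials of degree at most $d$ in $n$ variables with $f\in(f_1,\ldots,f_q)^\cC$ form a constructible set.
\item The obstruction locus of every forcing equation over a polynomial ring is Zariski closed.
\end{enumerate}
For $C^0$, $C^{0,\alpha}$ and $C^1$, the obstruction locus of every forcing system on every affine variety is Zariski closed and is compatible with $\Aut(\CC)$.
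\end{theorem}
\begin{proof}
For $C^\infty$, conditions (2)--(5) follow from Remark \ref{smooth}; in (4) we use that ideal membership can be tested with coefficients of degree bounded in terms of $n,q,d$.

Let $\cC$ be $C^{0,\alpha}$, $C^0$ or $C^1$. By Theorem \ref{arccriterion}, Corollary \ref{continuous} and Theorem \ref{c1}, respectively, solvability at a point is expressed by holomorphic tests. So $\sigma$ carries the obstruction locus of a system to that of the conjugate system. This gives (2) and (3). By Corollary \ref{Wcriterion} and Theorem \ref{improve}, solvability at $x$ is a semialgebraic condition on $x$ and the coefficients. Lemma \ref{constructible} with $K=\overline\QQ$ now gives (4). Taking for $K$ a countable algebraically closed field of definition of the system, it shows that the obstruction locus is constructible. Being closed in the complex topology, the locus is Zariski closed. This proves (5) and the last assertion.

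Now let $\cC$ be any other class. Then (5) fails by Theorem \ref{universal}, and (4) fails by Corollary \ref{family}, since $\RR$ is not constructible in $\CC$. Let $\sigma$ be different from the identity and from conjugation. Then $\sigma(\RR)\not\subseteq\RR$, because the only endomorphism of the field $\RR$ is the identity. Choose $c\in\RR$ with $\sigma(c)\notin\RR$. In the notation of Corollary \ref{family} we have $f_c\notin I_c^{\,\cC}$, whereas $\sigma(f_c)=f_{\sigma(c)}$ lies in the closure of $\sigma(I_c)=I_{\sigma(c)}$. So (3) and (2) fail.
\end{proof}

\begin{question}
Can the order $km+1$ in Theorem \ref{loss} be replaced by a function of $m$ alone? For $m=1$, Theorem \ref{c1} shows that no derivative is lost if one only asks for $C^1$ solutions of the conjugate systems.
\end{question}

\begin{question}
What is the least number of variables for which the $C^2$-closure of a polynomial ideal fails to commute with $\Aut(\CC)$? Does this happen in $\CC[z,w]$?
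\end{question}

\end{document}
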